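\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\prob}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\expn}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Holes and induced trees at the first moment threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every large constant $d$, with high probability, the longest induced cycle in $G(n,d/n)$ has length $\frac{2n\log d}{d+1}+O(n/d^{11/5})$; previously, only the leading term $(2\pm\eps)\frac nd\log d$ was known. We also prove that with high probability \emph{every} tree of bounded degree and order at most $(2-\eps)\frac nd\log d$ is an induced subgraph, which confirms a conjecture of Dragani\'c and of Cooley, Dragani\'c, Kang and Sudakov. Both results extend to growing~$d$.
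\end{abstract}

\section{Introduction}

This paper is about large induced paths, cycles (\emph{holes}) and trees in the binomial random graph $G(n,p)$. Throughout, we write $d=np$ and $q=\frac1{1-p}$, and $\log$ is the natural logarithm.

For constant $p$, Erd\H{o}s and Palka~\cite{EP} showed that with high probability (\textbf{whp}) the largest induced tree has order $\sim 2\log_q d$, and they asked what happens when $d$ is constant. In this sparse regime the second moment method no longer suffices. Frieze~\cite{Frieze} combined it with a concentration inequality to prove that, for large $d$, the independence number is \textbf{whp}
\begin{equation}\label{eq:frieze}
\frac{2n}{d}\left(\log d-\log\log d+1-\log 2\pm\eps\right),
\end{equation}
and Fernandez de la Vega~\cite{FdlV} used this to show that the largest induced tree has order $(2\pm\eps)\frac nd\log d$.

Progress on paths and cycles was slower. Frieze and Jackson~\cite{FJ} found holes of linear length, and \L{}uczak~\cite{Luczak} and Suen~\cite{Suen} reached the length $(1-\eps)\frac nd\log d$. The remaining factor $2$ was gained by Dragani\'c, Glock and Krivelevich~\cite{DGK}, who proved that the longest induced path and the longest hole have length $(2\pm\eps)\frac nd\log d$ whenever $d_0(\eps)\le d=o(n)$. To our knowledge this is still the best estimate for sparse random graphs; see~\cite{DLKM} for a recent account.

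Two problems have remained open. The first concerns precision. The error term in~\cite{DGK} is too large to decide even whether the longest hole is larger than the largest independent set. An error of $\eps n/d$, as in~\eqref{eq:frieze}, has since been achieved for induced forests~\cite{AK} and for induced forests of bounded degree~\cite{AKZ}. Akhmejanova, Kozhevnikov and Zhukovskii~\cite{AKZ} expected the same for most of the other classes whose leading term is known, and conjectured it for trees of bounded degree.

The second problem is to replace the path by an arbitrary given tree. Dragani\'c~\cite{Draganic} and Cooley, Dragani\'c, Kang and Sudakov~\cite{CDKS} conjectured that any given tree of bounded degree and order $(2-\eps)\log_q d$ is \textbf{whp} an induced subgraph, for $d_0/n\le p\le 0.99$; the problem is raised again in~\cite{DGK}. This is known for $p\ge n^{-1/2}\log^{10/9}n$, see~\cite{Draganic}. For constant $d$, the best result we know of is due to Gir\~ao and Hurley~\cite{GH}, who embedded all such trees of order $cn/(d\log^2 d)$. We solve both problems, for paths, cycles and trees, by one method.

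\subsection{Long induced paths and cycles}

Our main theorem shows that the first moment bound for holes is accurate far beyond its leading term.

\begin{theorem}\label{thm:hole}
There is $d_0$ such that, whenever $d_0\le d\le n^{2/3}$, \textbf{whp} the longest induced path and the longest induced cycle in $G(n,p)$ both have length
\[
\frac{2n\log d}{d+1}+O\left(\frac{n}{d^{11/5}}+\Big(\frac nd\Big)^{7/10}\right),
\]
where the implicit constant is absolute.
\end{theorem}

For $d\le n^{1/5}$, and in particular for constant $d$, this determines the second term of the expansion: the length is
\[
\frac{2n\log d}{d}-(2+o_d(1))\frac{n\log d}{d^2}.
\]
Comparing with~\eqref{eq:frieze}, the longest hole exceeds the independence number by $(2+o_d(1))\frac nd\log\log d$. The restriction $d\le n^{2/3}$ leaves no gap, as Dutta and Subramanian~\cite{DS} proved two-point concentration for $d\ge n^{1/2}\log^2 n$.

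Let us sketch the proof. The approach of~\cite{Frieze,CDKS,DGK} needs a Lipschitz graph parameter, so it produces an induced forest with small components, and these have to be connected afterwards without creating chords. We work in the opposite order. We first ignore chords, and show that \textbf{whp} the number of \emph{ordinary} cycles of the desired length is not much below its expectation. Then we declare the edges of $G(n,p)$ to be forbidden as chords, one at a time and in random order, and follow the number of surviving cycles.

A single pair $uv$ can destroy most of the survivors only if both $u$ and $v$ lie on most of them. A second moment estimate shows that there are few such vertices. It cannot show that there are none, and this is where the main idea enters. We start the process with a small random set of vertices missing, and return these vertices gradually. Forbidding the chord $uv$ does no more harm than deleting $v$, and it turns out that the gain from the returning vertices pays for all dangerous pairs. The outcome is a general statement, Lemma~\ref{lem:interpolation}, which turns many ordinary copies into one induced copy.

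\subsection{Induced trees}

The argument just described never has to repair a damaged copy, so it is insensitive to the shape of the graph we are looking for. This leads to the following result.

\begin{theorem}\label{thm:universal}
For every $\eps\in(0,1)$ there is $d_0$ such that the following holds whenever $d_0\le d=o(n)$ and $2\le\Delta\le d^{1-\eps}$. \textbf{Whp}, $G(n,p)$ contains an induced copy of every tree of maximum degree at most $\Delta$ and order at most $(2-\eps)\frac nd\log(d/\Delta)$.
\end{theorem}

The special case of a path is the main theorem of~\cite{DGK}. Together with the dense case in~\cite{Draganic}, Theorem~\ref{thm:universal} proves the conjecture from~\cite{Draganic,CDKS}. It gives more than was conjectured: all trees appear simultaneously, and the dependence on $\Delta$ is asymptotically optimal for sparse graphs (Remark~\ref{rem:tight}).

For bounded $\Delta$ we can locate the threshold to within $\eps n/d$, for any tree or family of trees. Let $\cT$ be a non-empty set of trees on the vertex set $[k]$ which is closed under relabelling, and put $a(\cT)=(|\cT|/k!)^{1/k}$. If $\cT$ consists of the copies of one tree $T$, then $a(\cT)=|\mathrm{Aut}(T)|^{-1/k}$. The expected number of induced subgraphs of $G(n,p)$ isomorphic to a member of $\cT$ is
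\begin{equation}\label{eq:first}
a(\cT)^k(n)_k\,p^{k-1}q^{-\binom{k-1}2}\le p^{-1}\left(a(\cT)\,d\,q^{-(k-3)/2}\right)^k.
\end{equation}

\begin{theorem}\label{thm:sharp}
For all $\eps\in(0,1)$ and $\Delta\ge2$ there is $d_0$ such that the following holds whenever $d_0\le d=o(n)$. Let $k=k(n)$ and $\cT=\cT(n)$ be as above, let $a=a(\cT)$, and suppose that all trees in $\cT$ have maximum degree at most~$\Delta$.
\begin{itemize}
\item[\rm(i)] If $k\le2\log_q((1-\eps)ad)$, then \textbf{whp} $G(n,p)$ contains an induced copy of some member of~$\cT$.
\item[\rm(ii)] If $k\ge2\log_q((1+\eps)ad)$, then \textbf{whp} it contains none.
\end{itemize}
\end{theorem}

Let $t_\Delta(k)$ be the number of trees on $[k]$ with maximum degree at most $\Delta\ge3$. It is shown in~\cite{AKZ} that $(t_\Delta(k)/k!)^{1/k}$ converges to an explicit constant $a_\Delta$, that $a_3=1+\sqrt2$, and that $a_\Delta\to e$ as $\Delta\to\infty$.

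\begin{cor}\label{cor:trees}
For all $\eps\in(0,1)$ and $\Delta\ge3$ there is $d_0$ such that, whenever $d_0\le d=o(n)$, \textbf{whp} the largest induced tree in $G(n,p)$ has order $2\log_q((1\pm\eps)ed)$, and the largest induced tree of maximum degree at most $\Delta$ has order $2\log_q((1\pm\eps)a_\Delta d)$.
\end{cor}

The first statement sharpens~\cite{FdlV}; for denser graphs, more precise results are known, see~\cite{Hofstad}. The second statement proves the conjecture of~\cite{AKZ} for all $p\to0$. Constant $p$ was already treated in~\cite{AKZ}.

\subsection{Notation}

We write $|H|$ and $e(H)$ for the numbers of vertices and edges of a graph $H$. A \emph{non-edge} of $H$ is a pair of non-adjacent vertices of $H$. As usual, $(n)_k=n(n-1)\cdots(n-k+1)$, $y_+=\max\{y,0\}$ and $0^0=1$.

The term \textbf{whp}, the hypothesis $d=o(n)$ and the symbol $\to$ refer to the limit $n\to\infty$. Inside proofs, $o(1)$ is a quantity which becomes arbitrarily small when first $d_0$ and then $n$ is taken large, and $f\ll g$ means $f=o(1)g$. We will use that $\frac nd\log d\gg\log n$ for $d_0\le d=o(n)$. By Chernoff's bound we mean the inequality $\prob{X\le\mu-t}\le e^{-t^2/(2\mu)}$ for a binomial variable $X$ of mean~$\mu$.

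\section{Interpolation}\label{sec:interpolation}

This section contains the tool behind all our results. Let $\cH$ be a family of subgraphs of $K_n$, equipped with a probability distribution $w$, and let $H_1,H_2$ be independent samples from $w$. Let $j$ be the number of their common edges. Let $i$ be the number of \emph{conflicts}, that is, of pairs which are an edge of one of the two graphs and a non-edge of the other. For $s\ge0$, define
\begin{equation}\label{eq:Rs}
R_s=\max_{0\le\theta\le1}\ q^{(1-\theta)\binom s2}\,\expn{p^{-j}\theta^{i}\,\IND\big(|V(H_1)\cap V(H_2)|=s\big)}.
\end{equation}
The values $\theta=1$ and $\theta=0$ correspond to the second moments of the numbers of ordinary and of induced copies, respectively.

\begin{lemma}\label{lem:interpolation}
Let $0<p\le1/2$, and suppose that $k\le|H|\le n/4$ for all $H\in\cH$. Given $x\ge1$, put
\[
s_0=\frac{k^2}{n}+x,\qquad \pi=q^{-16x},\qquad R=\sum_{s>s_0}\pi^{-s}R_s.
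\]
Let $G\sim G(n,p)$, let $W\subset[n]$ contain each vertex with probability $\pi$, independently of everything else, and set
\[
L=\sum_{H\in\cH:\ H\subset G[W]}w(H)\,\pi^{-|H|}p^{-e(H)}.
\]
Then, for every $M\ge ps_0^2$,
\[
\prob{\text{no $H\in\cH$ is an induced subgraph of $G$}}\le\prob{L<e^{-M}}+e^{-M}+n^4e^{8M}R.
\]
\end{lemma}

Here $L$ is a weighted count of ordinary subgraphs, normalised to have mean $1$. Typical intersections, of size about $k^2/n$, do not contribute to $R$. These are the terms which make the plain second moment method fail in sparse graphs.

Several known ideas are related to the proof. Following a subgraph count along a random process is the strategy of Johansson, Kahn and Vu~\cite{JKV}, and interpolation between sparse random models is used, for instance, in~\cite{BGT}. The comparison of one pair at a time in~\eqref{eq:pairs} is in the spirit of McDiarmid's coupling~\cite{McDiarmid}. Constraints on single vertices are compared with random edges, for a different purpose, in~\cite{AF}.

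\begin{proof}[Proof of Lemma~\ref{lem:interpolation}]
For $t\in[0,p]$, consider the following product measure. Each pair of vertices is \emph{active} with probability $t$, \emph{passive} with probability $p-t$, and \emph{absent} with probability $1-p$. Each vertex is \emph{present} with probability $\pi_t=\big(\frac{1-p}{1-t}\big)^{16x}$, so that $\pi_0=\pi$ and $\pi_p=1$. The pairs which are not absent form the graph $G$.

Call $H\in\cH$ \emph{valid} if all its vertices are present, none of its edges is absent, and none of its non-edges is active. If $H$ has $\bar e(H)$ non-edges, this has probability $P_t(H)=\pi_t^{|H|}p^{e(H)}(1-t)^{\bar e(H)}$. Define
\[
z_t(H)=e^{2M}(1-t)^{-s_0^2}\,\frac{w(H)}{P_t(H)},\qquad Z=\sum_{H\text{ valid}}z_t(H),\qquad \Psi(t)=\expn{\psi(Z)},
\]
where $\psi(y)=1/(1+y)$. At $t=0$ we have $Z=e^{2M}L$, so $\Psi(0)\le\prob{L<e^{-M}}+e^{-M}$. At $t=p$ the valid graphs are exactly the induced ones, and $\psi(Z)=1$ if there are none. It therefore suffices to prove that $\Psi(p)-\Psi(0)\le n^4e^{8M}R$.

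\medskip\noindent\emph{Step 1: the derivative.}
For a pair $uv$, let $Z_{uv}$ be the total weight of the valid graphs having $uv$ as a non-edge. For a vertex $v$, let $Z_v$ be the total weight of the valid graphs containing $v$. Put
\[
f=\psi(Z),\qquad \zeta=fZ,\qquad \alpha_{uv}=fZ_{uv},\qquad \beta_v=fZ_v.
\]
Then $0\le\alpha_{uv}\le\min\{\beta_u,\beta_v\}\le\zeta<1$, and
\[
\psi(Z-Z_{uv})-\psi(Z)=\frac{f\alpha_{uv}}{1-\alpha_{uv}},\qquad \psi(Z-Z_v)-\psi(Z)=\frac{f\beta_v}{1-\beta_v}.
\]
The function $\Psi$ is a finite sum of smooth functions. By the product rule, $(1-t)\Psi'(t)$ is the sum of contributions from the weights, from each vertex, and from each pair.

Since $(1-t)\frac{\partial}{\partial t}\log z_t(H)=s_0^2+\bar e(H)-16x|H|$, the weights contribute
\begin{equation}\label{eq:weights}
-\mathbb E\Big[f\Big(s_0^2\zeta+\sum_{uv}\alpha_{uv}-16x\sum_v\beta_v\Big)\Big].
\end{equation}
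Since $(1-t)\frac{\partial}{\partial t}\pi_t=16x\pi_t$, a vertex $v$ contributes
\begin{equation}\label{eq:vertices}
16x\pi_t\big(\expn{f\mid v\text{ present}}-\expn{f\mid v\text{ not present}}\big)=-16x\,\expn{\frac{f\beta_v}{1-\beta_v}}.
\end{equation}
Now fix a pair $uv$, and condition on the states of all vertices and all other pairs. Consider the graphs which satisfy all conditions for validity not involving $uv$. Let $A$, $B$ and $C$ be the total weights of those which, respectively, miss $u$ or $v$, have $uv$ as an edge, and have $uv$ as a non-edge. According as $uv$ is active, passive or absent, $(Z,Z_{uv})$ equals $(A+B,0)$, $(A+B+C,C)$ or $(A+C,C)$. So the conditional contribution of $uv$ is $(1-t)\xi$, where $\xi=\psi(A+B)-\psi(A+B+C)$. As $\psi$ is convex, $\xi\le\psi(A)-\psi(A+C)$, whence
\begin{equation}\label{eq:pairs}
(1-t)\xi\le(p-t)\xi+(1-p)\big(\psi(A)-\psi(A+C)\big).
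\end{equation}
The right side is the conditional expectation of $\psi(Z-Z_{uv})-\psi(Z)$. Thus $uv$ contributes at most $\expn{f\alpha_{uv}/(1-\alpha_{uv})}$.

When we add this to~\eqref{eq:weights} and~\eqref{eq:vertices}, the linear terms cancel. With $g(y)=y^2/(1-y)$, we obtain
\begin{equation}\label{eq:derivative}
(1-t)\Psi'(t)\le\expn{Y},\qquad\text{where}\quad Y=f\Big(\sum_{uv}g(\alpha_{uv})-16x\sum_vg(\beta_v)-s_0^2\zeta\Big).
\end{equation}

\medskip\noindent\emph{Step 2: a pointwise bound.}
Let $Q$ be the sum of $z_t(H)z_t(H')$ over all ordered pairs of valid graphs, not necessarily distinct, with more than $s_0$ common vertices. We claim that always $Y\le n^4Q$. Since $fg(\alpha_{uv})\le\psi(Z-Z_{uv})\le1$, we have $Y\le n^2$, so we may assume that $Q\le n^{-2}$.

Expanding the squares as sums over pairs of valid graphs gives
\begin{equation}\label{eq:squares}
2\sum_{uv}\alpha_{uv}^2\le s_0^2\zeta^2+n^2Q\qquad\text{and}\qquad\sum_v\beta_v^2\le s_0\zeta^2+nQ.
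\end{equation}
The average $\bar\beta$ of the $\beta_v$ lies between $k\zeta/n$ and $1/4$. Hence
\[
\sum_v(\beta_v-\bar\beta)^2=\sum_v\beta_v^2-n\bar\beta^2\le x\zeta^2+nQ\le2x.
\]
Call $v$ \emph{heavy} if $\beta_v>1/2$. Each heavy vertex contributes at least $1/16$ to the last sum, so there are at most $32x$ of them. As $g$ is increasing, $g(\alpha_{uv})\le\frac12(g(\beta_u)+g(\beta_v))$. The sum of $g(\alpha_{uv})$ over pairs of heavy vertices is therefore at most $16x\sum_vg(\beta_v)$. Every other pair has $\alpha_{uv}\le1/2$, and so $g(\alpha_{uv})\le2\alpha_{uv}^2$. By~\eqref{eq:squares}, these pairs contribute at most $s_0^2\zeta+n^2Q$. Thus $Y\le n^2Q$, and the claim follows.

\medskip\noindent\emph{Step 3: the mean of $Q$.}
Let $H,H'$ have $s$ common vertices, $j$ common edges and $i$ conflicts, and put $\theta=1-t/p$. If both graphs are valid, then every conflict is passive. Hence
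\[
\frac{\prob{H,H'\text{ valid}}}{P_t(H)P_t(H')}=\pi_t^{-s}p^{-j}\Big(\frac{p-t}{p(1-t)}\Big)^i(1-t)^{-\left(\binom s2-i-j\right)}\le\pi^{-s}p^{-j}\theta^iq^{(1-\theta)\binom s2},
\]
where we used that $1-t\ge(1-p)^{t/p}$. Also $(1-t)^{-s_0^2}\le e^{2ps_0^2}\le e^{2M}$. It follows that $\expn Q\le e^{8M}R$. By~\eqref{eq:derivative} and Step~2, $\Psi'(t)\le n^4e^{8M}R/(1-t)$. Integrating over $[0,p]$ finishes the proof, because $\log q\le1$.
\end{proof}

\section{Second moment}\label{sec:second}

Next we estimate the quantities $R_s$ from~\eqref{eq:Rs}. In this section we assume that $d_0\le d=o(n)$, $k\to\infty$ and $kp\le3\log d$. The independent graphs $H_1,H_2$ are chosen in one of two ways.
\begin{itemize}
\item[(T)] Both are uniform among the $a^k(n)_k$ trees in $K_n$ which are isomorphic to a member of $\cT$. Here $\cT$ is a family of trees on $[k]$ as in the introduction, with maximum degree at most $\Delta$, and $a=a(\cT)$. We put $k_1=k$.
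\item[(C)] They are uniformly random cycles in $K_n$ of lengths $k_1$ and $k$, where $k_1\le k$. We put $\Delta=2$.
\end{itemize}
Let $\bar s=k_1k/n$ be the expected number of common vertices. As in~\cite{Draganic,DGK}, we classify intersections by their number of components. The first lemma will be used for small and medium~$s$.

\begin{lemma}\label{lem:small}
In both settings, and for every $\Delta$, we have for all $s\ge1$ that
\begin{equation}\label{eq:medium}
R_s\le n\left(\frac{ek}{s}\cdot\frac{2(kp+\Delta)}{d}\cdot q^{s/2}\right)^s.
\end{equation}
In setting {\rm(C)}, we also have for all $0\le\lambda\le1/2$ that
\begin{equation}\label{eq:small}
R_s\le n\,q^{\binom s2}\exp\left(-\lambda(s-\bar s)+\lambda^2\bar s+O\Big(\frac{\bar s\log d}{d}\Big)\right).
\end{equation}
\end{lemma}

\begin{proof}
Fix $H_1$ and the isomorphism type $F$ of $H_2$, and view $H_2$ as the image of $F$ under a uniformly random injection $\sigma\colon V(F)\to[n]$. In setting (C), delete one edge of $F$; this changes $p^{-j}$ by a factor of at most $p^{-1}\le n$. So we may take $F$ to be a tree.

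Let $A\subset V(F)$ have size $s$, and let $\varphi\colon A\to V(H_1)$ be an injection. The probability that $\sigma^{-1}(V(H_1))=A$ and $\sigma|_A=\varphi$ is
\[
\frac{(n-k_1)_{k-s}}{(n)_k}\le\Big(1-\frac{k_1}n\Big)^{k-s}(n-k)^{-s}\le e^{-\bar s}(n-2k)^{-s}.
\]
Let $c(A)$ be the number of components of $F[A]$. Root each of them and choose $\varphi$ from the roots outwards. Every vertex has at most $k_1$ possible images, and at most $\Delta$ of these make the edge to its parent a common edge. So $\sum_\varphi p^{-j}\le k_1^{c(A)}(k+\Delta/p)^{s-c(A)}$. Writing $\kappa=\frac{k_1}{n-2k}$ and $\rho=\frac{k+\Delta/p}{n-2k}$, we get
\[
R_s\le n\,q^{\binom s2}e^{-\bar s}\sum_{|A|=s}\kappa^{c(A)}\rho^{s-c(A)}.
\]
Since $\kappa\le\rho\le2(kp+\Delta)/d$, this implies~\eqref{eq:medium}.

In setting (C), $F$ is a path. A set $A$ is determined by stating, for each vertex, whether a component of $F[A]$ starts there, and if so how long it is. As $\rho$ and $k/n$ are $O(\log d/d)$,
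\[
\sum_{A\subset V(F)}e^{\lambda|A|}\kappa^{c(A)}\rho^{|A|-c(A)}\le\Big(1+\frac{e^\lambda\kappa}{1-e^\lambda\rho}\Big)^k\le\exp\Big(e^\lambda\bar s+O\Big(\frac{\bar s\log d}d\Big)\Big).
\]
Now~\eqref{eq:small} follows from $e^\lambda\le1+\lambda+\lambda^2$.
\end{proof}

When $s$ is close to $k$, the bound~\eqref{eq:medium} is too weak for our sharper results, and we have to make use of the conflicts.

\begin{lemma}\label{lem:large}
Suppose in addition that $kp\ge1.9\log d$, and let $\Lambda=q^{\binom k2}/\big((n)_kp^k\big)$.
\begin{itemize}
\item[\rm(a)] In setting {\rm(C)}, we have $R_s\le n^2\Lambda$ for all $s\ge k/2$.
\item[\rm(b)] For all $\eps>0$ and $\Delta\ge2$ there are $\delta\in(0,1/2)$ and $d_0$ such that, in setting {\rm(T)}, we have $R_s\le e^{\eps k}a^{-k}\Lambda$ for all $s\ge(1-\delta)k$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $s=k-r\ge k/2$ and $c=s-j$. Since $\binom s2\ge k^2/9$ and $i\le2k$, for every $\theta\ge0$ we have
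\[
\theta^iq^{-\theta\binom s2}\le\theta^ie^{-\theta pk^2/9}\le\Big(\frac{9i}{epk^2}\Big)^i\le\Big(\frac7{kp}\Big)^i.
\]
Moreover, $\binom k2-\binom s2\ge0.74rk$, so $q^{\binom s2}\le q^{\binom k2}d^{-4r/3}$. Finally, $p^{-j}=p^{-k}p^c(d/n)^r$.

Suppose that, for every choice of $H_1$, at most $n^rN_{r,c}$ choices of $H_2$ have parameters $r$ and $c$, and that each of them has $i\ge2(c-c_0)$, where $c_0$ depends only on $r$. If $H_2$ is uniform among $\nu(n)_k$ graphs, then the above estimates give
\begin{equation}\label{eq:large}
R_s\le\frac{\Lambda}{\nu}\,d^{-r/3}\sum_{c}N_{r,c}\,p^c\Big(\frac7{kp}\Big)^{2(c-c_0)_+}.
\end{equation}
Let $J$ be the graph formed by the common vertices and the common edges of $H_1$ and $H_2$.

(a) Here $\nu=1/(2k)$. Each of the two cycles has at least $s-r$ edges inside $V(J)$. Thus $i\ge2(s-r-j)$, and we can take $c_0=r$. If $c=0$, then $H_2=H_1$. Otherwise $J$ consists of $c$ disjoint arcs of $H_1$. These are determined by their first vertices (at most $\binom kc$ choices) and by the numbers of vertices skipped between consecutive arcs (at most $2^{r+c}$ choices). To obtain $H_2$, we order and orient the arcs (at most $c!\,2^c$ choices), decide how many new vertices follow each arc (at most $2^{r+c}$ choices), and select the new vertices (at most $n^r$ choices). So we can take $N_{r,c}=4^r(8k)^c$. As $kp$ is large, every summand in~\eqref{eq:large} is at most $(32kp)^r\le d^{r/3}$. Hence $R_s\le2k(k+1)\Lambda\le n^2\Lambda$.

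(b) Here $\nu=a^k$. Each of the two trees has at least $s-1-\Delta r$ edges inside $V(J)$, so we can take $c_0=\Delta r+1$. The forest $J$ has $c\ge1$ components, and it misses $r$ vertices and $r+c-1$ edges of $H_1$. Together with the $r$ new vertices it forms a spanning forest of $H_2$ with $m=r+c$ components. The number of trees on $k$ given vertices which contain a given spanning forest with component orders $y_1,\dots,y_m$ is $k^{m-2}y_1\cdots y_m$ (see~\cite{Moon}), and this is at most $k^m(k/m)^m$. So the number of choices for $H_2$ is at most
\[
\binom kr\binom k{m-1}\frac{n^r}{r!}\,k^m\Big(\frac km\Big)^m\le n^rk^c\Big(\frac{ek}m\Big)^{4m},
\]
where we used that $(ek/y)^y$ is increasing for $0<y\le k$. Since $(kp)^{c_0}\le kp\cdot d^{r/3}$, inequality~\eqref{eq:large} becomes
\[
R_s\le a^{-k}\Lambda\cdot kp\sum_{c=1}^s\Big(\frac{ek}{r+c}\Big)^{4(r+c)}\Big(\frac{49}{kp}\Big)^{(c-c_0)_+}.
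\]
Choose $\delta<1/(4\Delta)$ so small that $(ek/y)^{4y}\le e^{\eps k/2}$ for $y\le4\Delta\delta k$, and let $r\le\delta k$. The summands with $c\le3\Delta\delta k$ are at most $e^{\eps k/2}$. The others have $c-c_0\ge\delta k$, so they are at most $e^{4k}(49/kp)^{\delta k}\le1$ if $d_0$ is large. As $k^2p\le e^{\eps k/2}$, this proves (b).
\end{proof}

\section{Embedding}\label{sec:trees}

We now prove Theorems~\ref{thm:universal} and~\ref{thm:sharp}. The missing ingredient is a lower bound on the number of ordinary copies of a tree. We obtain it from the embedding method of Friedman and Pippenger~\cite{FP}, as refined by Haxell~\cite{Haxell}, by counting the available choices at each step. An \emph{embedding} is an injective homomorphism.

\begin{lemma}\label{lem:trees}
For every $0<\eta\le1/12$ there is $d_0$ such that the following holds for $d_0\le d\le\eta n$. With probability at least $1-e^{-\eta^3n/8}$, every tree of order $k\le\eta^2n/2$ and maximum degree at most $\eta d$ has at least $(1-6\eta)^kn^kp^{k-1}$ embeddings into $G(n,p)$.
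\end{lemma}

\begin{proof}
Let $m=\lfloor\eta/p\rfloor$, so that $dm\ge\eta n/2$, and let $b=\lfloor(1-5\eta)d\rfloor$. Write $\Gamma(X)$ for the set of all vertices with a neighbour in $X$. If $m\le|X|\le3m$, then $|\Gamma(X)\sm X|$ is binomial with mean between $(1-2\eta)d|X|$ and $d|X|$. By Chernoff's bound,
\begin{equation}\label{eq:expansion}
|\Gamma(X)\sm X|\ge(1-3\eta)d|X|\qquad\text{whenever }m\le|X|\le3m,
\end{equation}
except with probability $\sum_{y\ge m}(2ed/\eta)^ye^{-\eta^2dy/2}\le e^{-\eta^2dm/4}\le e^{-\eta^3n/8}$. Assume from now on that~\eqref{eq:expansion} holds.

Let $B$ be a largest set, possibly empty, with $|B|\le3m$ and $|\Gamma(B)\sm B|\le(b+1)|B|$. By~\eqref{eq:expansion}, $|B|<m$. Call a set $X$ \emph{small} if $X\subset[n]\sm B$ and $|X|\le2m$. Every small set satisfies $|\Gamma(X)\sm B|\ge(b+1)|X|$, since otherwise it could be added to~$B$.

Root the given tree, and embed it one vertex at a time, parents before children. Consider a partial embedding with image $U\subset[n]\sm B$. For $v\in U$, let $\mathrm{ch}(v)$ be the number of children attached to $v$ so far, and let $\mathrm{ch}(v)=0$ for $v\notin U$. Define the surplus
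\[
\mathrm{sur}(X)=|\Gamma(X)\sm(U\cup B)|-\sum_{v\in X}(b-\mathrm{ch}(v)),
\]
which is an integer-valued submodular function. The embedding is \emph{good} if all small sets have non-negative surplus. Mapping the root to any of the at least $(1-\eta)n$ vertices outside $B$ gives a good embedding. It remains to show that a good embedding has at least $(1-6\eta)d$ good extensions by the next vertex, which is to be attached to $v\in U$, say.

Call a small set \emph{tight} if its surplus is zero. By~\eqref{eq:expansion}, a small set with at least $m$ elements has surplus at least $2\eta dm-k-m>0$. So tight sets have fewer than $m$ elements. The union of two tight sets is thus small, and it is tight by submodularity. Hence the union $X^*$ of all tight sets not containing $v$ is tight. Since $\mathrm{sur}(X^*\cup\{v\})\ge0$, the vertex $v$ has at least $b-\mathrm{ch}(v)\ge(1-6\eta)d$ neighbours $u$ outside $U\cup B\cup\Gamma(X^*)$. Attaching such a $u$ to $v$ lowers the surplus of a set $X$ only if $v\notin X$ and $u\in\Gamma(X)$, and then only by one. No such set is tight, so the extension is good.
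\end{proof}

In the next two proofs we apply Lemma~\ref{lem:interpolation} with the uniform distribution from setting (T). If the conclusion of Lemma~\ref{lem:trees} holds in $G[W]\sim G(|W|,p)$ for all trees in $\cT$, then
\begin{equation}\label{eq:Ltrees}
L\ge\left((1-6\eta)\frac{|W|}{\pi n}\right)^k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $k=\lfloor(2-\eps)\frac nd\log(d/\Delta)\rfloor$, and note that $k\gg\log n$. A smaller tree can be extended by a path at a leaf, so it suffices to consider trees of order exactly $k$. There are at most $4^k$ of these up to isomorphism. Fix one of maximum degree at most $\Delta$, and let $\cT$ consist of its copies. As $4<e^2$, it is enough to show that it fails to be an induced subgraph with probability $O(e^{-2k})$.

Apply Lemma~\ref{lem:interpolation} with $x=k/\sqrt{\log d}$ and $M=8k$. We have $s_0\le2x$, so $ps_0^2\le M$ as required. Also $\pi=d^{-o(1)}$, so that $\pi n\gg k$ and $\pi d\gg\Delta$. By Chernoff's bound and Lemma~\ref{lem:trees} with $\eta=1/12$, we have both $|W|\ge\pi n/2$ and~\eqref{eq:Ltrees}, except with probability $e^{-\Omega(\pi n)}\le e^{-2k}$. In that case $L\ge4^{-k}\ge e^{-M}$.

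For $x<s\le k$, we have
\[
\frac{ek}s\cdot\frac{2(kp+\Delta)}{\pi d}\cdot q^{s/2}\le d^{o(1)}\,\frac\Delta d\Big(\frac d\Delta\Big)^{1-\eps/2}\le d^{-\eps^2/3}.
\]
So~\eqref{eq:medium} gives $R\le n^2\exp(-\eps^2k\sqrt{\log d}/3)$. Hence $n^4e^{8M}R\le e^{-2k}$, and Lemma~\ref{lem:interpolation} bounds the failure probability by $3e^{-2k}$.
\end{proof}

\begin{remark}\label{rem:tight}
For $d\le\sqrt n$ and every $\Delta$ allowed in Theorem~\ref{thm:universal}, the factor $2-\eps$ cannot be replaced by $2+\eps$. Indeed, take a caterpillar of order $k=\lfloor(2+\eps)\frac nd\log(d/\Delta)\rfloor$ in which $\lfloor k/(\Delta-1)\rfloor$ vertices of the spine carry $\Delta-2$ leaves each. Permuting these leaves shows that $a(\cT)=O(1/\Delta)$, so~\eqref{eq:first} tends to zero.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
A tree in $\cT$ has at most $k\Delta^{k-1}$ automorphisms, so $1/(2\Delta)\le a\le e$, the upper bound being due to Cayley's formula. In case (ii) we thus have $k\ge1/p$, and~\eqref{eq:first} is at most $p^{-1}(q^{3/2}/(1+\eps))^k\to0$.

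For (i), we may assume that $kp\ge1.9\log d$, as otherwise Theorem~\ref{thm:universal} applies. Note that $q^{k/2}\le(1-\eps)ad$, and in particular $kp\le3\log d$. Let $\delta$ be given by Lemma~\ref{lem:large}(b) for $\eps/5$ and $\Delta$. We apply Lemma~\ref{lem:interpolation} with
\[
x=\frac{\eps}{100p}\qquad\text{and}\qquad M=\frac{\delta x\log d}{20}.
\]
Then $\pi\ge e^{-\eps/5}$, $s_0\le2x$, $ps_0^2\le x\le M$ and $M\gg\log n$. Let $\eta=\eps\delta/10^5$. \textbf{Whp} we have $|W|\ge(1-\eta)\pi n$ and~\eqref{eq:Ltrees}, and then $L\ge e^{-8\eta k}\ge e^{-M}$.

If $x<s<(1-\delta)k$, then $k/s=d^{o(1)}$ and $q^{s/2}\le(ed)^{1-\delta}$, so~\eqref{eq:medium} gives $\pi^{-s}R_s\le nd^{-\delta x/2}$. If $s\ge(1-\delta)k$, then Lemma~\ref{lem:large}(b) gives
\[
\pi^{-s}R_s\le\left(\frac{e^{2\eps/5}q^{k/2}}{ad(1-k/n)}\right)^k\le e^{-\eps k/2}\le d^{-x}.
\]
Therefore $R\le n^2e^{-10M}$, and all three terms in the bound of Lemma~\ref{lem:interpolation} tend to zero.
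\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
An induced tree contains induced trees of all smaller orders. So the statement on bounded degree follows from Theorem~\ref{thm:sharp}, applied with $\eps/2$ to the family of all trees on $[k]$ of maximum degree at most $\Delta$. Choosing $\Delta$ large in terms of $\eps$ gives the lower bound for unrestricted trees. The upper bound follows from~\eqref{eq:first}, since $a(\cT)\le e$ for every family~$\cT$.
\end{proof}

\section{Connecting}\label{sec:cycles}

For Theorem~\ref{thm:hole} we need a much more accurate count than the one in Lemma~\ref{lem:trees}. Throughout this section, $d_0\le d\le n^{2/3}$ and
\[
D=\min\{d,(n/d)^{1/4}\},\qquad M=D^{-1.42}\,\frac nd.
\]
Note that $d^{1/8}\le D\le d$, so $\log d=D^{o(1)}$, and that $M\ge n^{1/5}$.

\begin{lemma}\label{lem:cycles}
Let $n/2\le n'\le n$ and $\frac nd\le k\le2\frac nd\log d$. Then \textbf{whp}, uniformly in $n'$ and $k$, the graph $G(n',p)$ contains at least $e^{-M}(n')_kp^k$ cycles whose length lies between $k-M$ and~$k$.
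\end{lemma}

We will count linear forests, and then connect the components of each forest into a cycle. Joining the end segments of paths by depth-first search is an idea from~\cite{DGK}, which in turn uses~\cite{BKS}. Since chords do not concern us here, we can use longer connections and lose far fewer vertices. Put
\[
\ell=\lceil D^{1.9}\rceil,\qquad N=\Big\lfloor\frac k{\ell+5}\Big\rfloor,\qquad \eta=D^{-1.44}.
\]
Since $k\ge n/d\ge D^4$, we have $N\ge\max\{\ell,\,n/d^3,\,n^{1/6}\}$. Moreover, $\eta\ell\gg1$, $Np\ll1$, $k-N\ell\le\eta k$ and $\eta k\log d\ll M$. An \emph{$\ell$-path} is a path on $\ell$ vertices together with a direction.

\begin{prop}\label{prop:paths}
Let $n/3\le m\le n$. With probability at least $1-e^{-3N}$, the number of $\ell$-paths in $G(m,p)$ is at least half of its expectation.
\end{prop}

\begin{proof}
We may ignore directions. Janson's inequality~\cite[Theorem~2.14]{JLR} bounds the failure probability by $\exp(-\mu^2/(8\bar\Delta))$. Here $\mu$ is the expected number of paths, and $\bar\Delta$ is the expected number of ordered pairs of paths, possibly equal, which share an edge. Let $P$ be a fixed path on $\ell$ vertices in $K_m$, and let $P'$ be a uniformly random one. Then
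\[
\bar\Delta/\mu^2\le\sum_{\emptyset\ne J\subset E(P)}p^{-|J|}\,\prob{J\subset E(P')}.
\]
If $J$ forms $c$ subpaths, then choosing their positions and directions in $P'$ shows that $\prob{J\subset E(P')}\le(2\ell)^c(4/n)^{|J|+c}$. Describing $J$ by the first vertices and the lengths of its subpaths, and using $\ell^2\le n$, we get
\[
\bar\Delta/\mu^2\le\Big(1+\frac{8\ell}n\sum_{y\ge1}(4/d)^y\Big)^\ell-1=O\Big(\frac{\ell^2}{nd}\Big).
\]
This suffices, because $\frac{nd}{\ell^2N}\ge\frac{nd}{\ell k}\ge\frac{d^2}{2\ell\log d}\gg1$.
\end{proof}

Let $F$ be a collection of $N$ vertex-disjoint $\ell$-paths in $K_{n'}$. For $P,P'\in F$, a \emph{link} from $P$ to $P'$ is a path in $G(n',p)$ from one of the last $\lceil\eta\ell\rceil$ vertices of $P$ to one of the first $\lceil\eta\ell\rceil$ vertices of $P'$, with exactly five inner vertices, all outside $V(F)$. We call $F$ \emph{linkable} if the following holds: for all disjoint $\cS,\cS'\subset F$ of size $\lceil\eta N\rceil$ and every set $X$ of at most $5N$ vertices outside $V(F)$, some link from a member of $\cS$ to a member of $\cS'$ avoids $X$. This event does not depend on the pairs inside~$V(F)$.

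\begin{prop}\label{prop:link}
Every fixed $F$ is linkable with probability at least $1-e^{-3N}$. If $F$ is linkable and contained in $G(n',p)$, then $G(n',p)$ has a cycle of length at most $k$ whose edge set differs from that of $F$ in $O(\eta k)$ edges.
\end{prop}

\begin{proof}
Fix $\cS$, $\cS'$ and $X$. Let $A_0$ be the union of the final segments of the paths in $\cS$, and $B$ the union of the initial segments of the paths in $\cS'$. Both sets have size at least $u=\eta^2N\ell$, and $n/d^4\le u\le n/80$. Take five disjoint sets $U_1,\dots,U_5$ of size at least $n/20$ outside $V(F)\cup X$. For $h=1,\dots,5$ in turn, reveal the set $A_h$ of vertices in $U_h$ with a neighbour in $A_{h-1}$.

Given $A_{h-1}$, the size of $A_h$ is binomial with mean at least $\frac1{40}\min\{n,d|A_{h-1}|\}$. By Chernoff's bound and induction, $|A_h|\ge\min\{n/80,(d/80)^hu\}$ for all $h$, except with probability $5\exp(-\min\{n,du\}/320)$. In particular, $|A_5|\ge n/80$. Then there is an edge between $A_5$ and $B$ except with probability $e^{-du/80}$, and such an edge completes a link. Now $\min\{n,du\}\ge D^{0.02}N\gg N\log d$. Since $N\ge n/d^3$, there are only $d^{O(N)}$ choices of $\cS$, $\cS'$ and $X$, and the first assertion follows from a union bound.

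For the second assertion, we run a depth-first search on $F$. Initially all paths are unvisited, and the stack and the set $X$ are empty. If the stack is empty, push an unvisited path. Otherwise, look for a link avoiding $X$ from the top path to an unvisited path. If there is one, push the latter path and add the inner vertices of the link to $X$. If there is none, remove the top path from the stack and call it finished.

The set $X$ only grows, and $|X|\le5N$. So at all times, no link from a finished path to an unvisited path avoids $X$. Each step lowers the number of unvisited paths minus the number of finished paths by one. Stop when these numbers are equal. As $F$ is linkable, both are then less than $\lceil\eta N\rceil$. The remaining paths are on the stack, and consecutive ones are joined by internally disjoint links. There is a further link avoiding $X$ from one of the top $\lceil\eta N\rceil$ paths to one of the bottom $\lceil\eta N\rceil$ paths, and it closes a cycle. This cycle visits all but $4\lceil\eta N\rceil$ paths of $F$, omits at most $2\lceil\eta\ell\rceil$ vertices of each path it visits, and has at most $5N$ vertices outside $F$. Its length is at most $N(\ell+5)\le k$.
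\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cycles}]
For $0\le h\le N$, let $X_h$ be the number of sequences of $h$ vertex-disjoint $\ell$-paths in $G=G(n',p)$. Then $X_0=1$ and $\expn{X_{h+1}}=\mu_h\expn{X_h}$, where $\mu_h=(n'-h\ell)_\ell\,p^{\ell-1}$. A sequence of $h<N$ paths is \emph{bad} if fewer than $\mu_h/2$ of the $\ell$-paths in $G$ are disjoint from it. A sequence of $N$ paths is \emph{bad} if it is not linkable. Let $B_h$ be the number of bad sequences among those counted by~$X_h$.

Whether a given sequence is bad is independent of whether its edges are in $G$. By Propositions~\ref{prop:paths} and~\ref{prop:link}, we therefore have $\expn{B_h}\le e^{-3N}\expn{X_h}$. By Markov's inequality, with probability at least $1-(N+1)e^{-N}$ we have $B_h\le e^{-2N}\expn{X_h}\le\frac124^{-N}\expn{X_h}$ for all $h$. Also, \textbf{whp} $e(G)\le nd$. Assume that these events hold.

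Since $X_{h+1}\ge(X_h-B_h)\mu_h/2$, induction gives $X_h\ge4^{-h}\expn{X_h}$ for all $h$, and so $X_N-B_N\ge\frac124^{-N}\expn{X_N}$. Each edge set arises from at most $2^NN!$ sequences. The number of distinct edge sets of linkable collections in $G$ is thus at least
\[
\frac{(n')_{N\ell}\,p^{N\ell-N}}{2\cdot8^NN!}\ge\frac{(n')_{N\ell}\,p^{N\ell}}{(16Np)^N}\ge(n')_{N\ell}\,p^{N\ell}\ge d^{-\eta k}(n')_kp^k.
\]
Proposition~\ref{prop:link} assigns to each of them a cycle, whose length lies between $k-O(\eta k)\ge k-M$ and $k$. The edge set can be recovered from the cycle by naming $O(\eta k)$ edges of $G$. Since $e(G)/(\eta k)\le d^4$, each cycle is obtained at most $d^{O(\eta k)}$ times. The lemma follows, because $\eta k\log d\ll M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hole}]
Let $k^*=\frac{2n\log d}{d+1}$ and
\[
x=D^{-6/5}\,\frac nd=\max\Big\{\frac n{d^{11/5}},\Big(\frac nd\Big)^{7/10}\Big\}.
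\]
Deleting a vertex from a hole leaves an induced path. So it suffices to prove the upper bound for paths and the lower bound for cycles.

The expected number of induced paths of order $k$ is at most
\[
(n)_kp^{k-1}(1-p)^{\binom{k-1}2}\le n\exp\left((k-1)\Big(\log d-\frac{(d+1)(k-2)}{2n}\Big)\right).
\]
For $k=\lceil k^*+\log n\rceil+2$, this is at most $nd^{-\log n}\to0$. As $\log n\ll x$, this proves the upper bound.

For the lower bound, let $k_+=\lfloor k^*-40x\rfloor$ and $k_-=\lceil k_+-M\rceil$. Since $M\ll x$, it suffices to find a hole whose length lies in $[k_-,k_+]$. Let $\cH$ be the family of all cycles in $K_n$ with such a length. Define $w$ by choosing first the length and then the cycle uniformly at random. We apply Lemma~\ref{lem:interpolation} with the above $x$, and with $k_-$ and $3M$ in place of $k$ and $M$. Note that
\begin{equation}\label{eq:sizes}
k_+^2/n\le D^{-1+o(1)}\,\frac nd\qquad\text{and}\qquad1-\pi\le17px=17D^{-6/5}.
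\end{equation}
In particular, $ps_0^2\le D^{-2+o(1)}n/d\le M$ and $(1-\pi)k_+^2/n\le M/10$. We have to show that \textbf{whp} $L\ge e^{-3M}$, and that $n^4e^{24M}R\to0$.

We begin with $L$. The variance of $n'=|W|$ is at most $(1-\pi)n$. By Chebyshev's inequality, $n'\ge\pi n-Mn/(10k_+)\ge n/2$, except with probability $10/M\to0$. In that case, for $0\le h<k_+$,
\[
\frac{n'-h}{\pi(n-h)}\ge1-\frac2n\Big(\frac{Mn}{10k_+}+(1-\pi)k_+\Big)\ge1-\frac{2M}{5k_+},
\]
and so $(n')_{k_+}\ge e^{-M}\pi^{k_+}(n)_{k_+}$. The function $k\mapsto(n)_k(\pi p)^k$ is increasing for $k\le k_+$. Hence every member of $\cH$ in $G[W]$ contributes at least $1/\big(n\,(n)_{k_+}(\pi p)^{k_+}\big)$ to $L$. Lemma~\ref{lem:cycles}, applied with $k=k_+$, now shows that \textbf{whp} $L\ge e^{-2M}/n\ge e^{-3M}$.

We turn to $R$. Conditioning on the lengths of the two cycles, it is enough to bound $\sum_{s>s_0}\pi^{-s}R_s$ in setting (C), uniformly over $k_-\le k_1\le k\le k_+$. Let $\lambda=D^{-0.21}$, so that $\lambda x=D^{-1.41}n/d\gg M$. We distinguish three ranges of~$s$.

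First, let $s_0<s\le D^{-1/4}n/d$, and put $y=s-\bar s$. As $\bar s\le k_-^2/n+M$, we have $y\ge x/2$. As $x\le s$, we have $\pi^{-s}q^{\binom s2}=\exp(O(ps^2))=\exp(O(p\bar s^2+py^2))$. Here $py\le D^{-1/4}\ll\lambda$. By~\eqref{eq:sizes}, each of $p\bar s^2$, $\lambda^2\bar s$ and $\bar s\log d/d$ is at most $D^{-1.42+o(1)}n/d\ll\lambda y$. So~\eqref{eq:small} gives
\[
\pi^{-s}R_s\le ne^{-\lambda y/2}\le ne^{-\lambda x/4}.
\]

Next, let $D^{-1/4}n/d<s<k/2$. Then $k/s\le d^{1/4+o(1)}$ and $q^{s/2}\le d^{1/2+o(1)}$. So~\eqref{eq:medium} gives $\pi^{-s}R_s\le nd^{-s/5}\le ne^{-x}$.

Finally, let $s\ge k/2$. By Lemma~\ref{lem:large}(a), $\pi^{-s}R_s\le n^2\pi^{-k}\Lambda$. We have $\log q=p+O(p^2)$ and $\frac1k\log\big((n)_k/n^k\big)\ge-\frac k{2n}-\frac{k^2}{n^2}$. Both $p^2k$ and $k^2/n^2$ are $o(px)$. Therefore
\[
\frac1k\log\big(\pi^{-k}\Lambda\big)\le17px+\frac{(d+1)k}{2n}-\log d=17px-\frac{d+1}{2n}(k^*-k)\le-3px,
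\]
and thus $\pi^{-s}R_s\le n^2e^{-x}$.

Altogether, $R\le n^3e^{-\lambda x/4}$. Since $\lambda x\gg M\ge n^{1/5}$, we conclude that $n^4e^{24M}R\to0$, as required.
\end{proof}

\section{Concluding remarks}

\begin{itemize}
\item We have not tried to optimise the exponent $11/5$ in Theorem~\ref{thm:hole}. It is limited by the accuracy of Lemma~\ref{lem:cycles}, and not by the contribution of large intersections. The proof of Lemma~\ref{lem:large}(a) suggests that near-longest holes are typically far apart from each other, like the solutions of the `locked' problems of Zdeborov\'a and M\'ezard~\cite{ZM}. It is therefore natural to ask whether the error for large constant $d$ is in fact $nd^{-3+o_d(1)}$.

\item Lemma~\ref{lem:interpolation} makes no assumption on the structure of the graphs in $\cH$. It can be tried on any family for which one can count ordinary copies and bound the contribution of large intersections. Like the earlier proofs of the constant~$2$, it gives no efficient way of finding the induced subgraph.
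\end{itemize}

\end{document}
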